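# The Bohnenblust–Hille constants are subpolynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the optimal constants in the Bohnenblust–Hille inequality of degree $m$ are at most $m^{C/\log\log m}$. This holds for real multilinear forms, complex multilinear forms and complex polynomials. In each case, all previous upper bounds grew at least like a fixed positive power of $m$. The main new tool is a Khinchine inequality for bounded polynomials with spread spectrum, proved by analytic continuation of a resampling process.

## 1. Introduction

For $\ell>0$ put $p_\ell=2\ell/(\ell+1)$. Bohnenblust and Hille [5] proved that every complex $m$-homogeneous polynomial $f=\sum a_\alpha z^\alpha$ satisfies
$$\|a\|_{p_m}\le D_m\|f\|_{L^\infty(\mathbb T^n)},$$
with a constant independent of $n$. They proved the same for $m$-linear forms on $\ell_\infty^n$. We write $D_m$, $B_m^{\mathbb R}$ and $B_m^{\mathbb C}$ for the optimal polynomial, real multilinear and complex multilinear constants. A multilinear form is a polynomial, so $B_m^{\mathbb C}\le D_m$.

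**Previous results.** For multilinear forms, the best upper bounds date from 2014 and are due to Bayart, Pellegrino and Seoane-Sepúlveda [4]:
$$B_m^{\mathbb R}\le Cm^{0.3648\ldots},\qquad B_m^{\mathbb C}\le Cm^{0.2113\ldots}.$$
For polynomials, an exponential bound was proved in [7] and a subexponential one in [4]. In 2026 Pellegrino and Teixeira [16] proved polynomial growth. Their sharpest estimate (see also [17, §1]) is
$$D_m\le \sqrt m\,\exp\big(C\sqrt{\log m}\,\log\log m\big).$$
The known lower bounds are constants: $B_m^{\mathbb R}\ge 2^{1-1/m}$ [9] and $\liminf D_m\ge2$ [16].

We show that none of the three sequences grows like a power of $m$.

**Theorem 1.** *There is an absolute constant $C$ such that, for all $m\ge3$,*
$$B_m^{\mathbb R}\le m^{C/\log\log m}\qquad\text{and}\qquad B_m^{\mathbb C}\le D_m\le m^{C/\log\log m}.$$

We do not prove boundedness, which is conjectured for multilinear forms in [15]. Nor do we treat general polynomials on the Boolean cube, for which polynomial bounds are known [10, 2].

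**Consequences.** Let $C_{\mathbf q}^{(m)}$ be the optimal constant in the real anisotropic inequality with admissible exponents $\mathbf q\in[1,2]^m$, and let $d(\mathbf q)=\max q_i-\min q_i$. Núñez-Alarcón, Pellegrino, Santos, Serrano-Rodríguez and Teixeira [14] found the threshold for superpolynomial growth of these constants. Theorem 1 gives the threshold for subpolynomial growth.

**Corollary 2.** *For $m\ge3$ and every admissible $\mathbf q$,*
$$\frac{\log 2}{4}(m-1)\,d(\mathbf q)\le\log C^{(m)}_{\mathbf q}\le 2m\,d(\mathbf q)+\frac{C\log m}{\log\log m}.$$
*Hence $C^{(m)}_{\mathbf q^{(m)}}=m^{o(1)}$ if and only if $m\,d(\mathbf q^{(m)})=o(\log m)$.*

*Proof.* Put $\varepsilon=d(\mathbf q)+2/(m+1)$. Sections 2–3 of [14] contain the lower bound and the bound $C_{\mathbf q}^{(m)}\le2^{(m-1)/2}$, which suffices for $\varepsilon>1/4$. For $\varepsilon\le1/4$ they give $C_{\mathbf q}^{(m)}\le e^{m\varepsilon/3}B_k^{\mathbb R}$ for some $k\le m$. Apply Theorem 1. ∎

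By Hölder's inequality, as in [13], Theorem 1 also shows that every $m$-player XOR game with $n$ questions per player has classical bias at least $m^{-o(1)}n^{-(m-1)/2}$.

**The idea of the proof.** The standard method [8, 4, 16] lowers the degree by giving random values to some of the variables and applying a Khinchine inequality. Each halving of the degree costs a constant factor, which produces a power of $m$. We divide the degree by $(\log m)^{1/40}$ at constant cost.

In terms of entropy, the cost is the information that the chosen values carry about the rest of a random monomial. Section 3 uses the supremum norm to show that variables of small influence carry little information. The influential variables are few. We fix them first, and Shearer's inequality [6] then shows that only a small share of their information concerns the part of the monomial that we keep.

We borrow three further ideas: pinning a random set of coordinates [12, 18], spread measures and their random enlargements [1], and the description of entropy through adapted drifts, which goes back to Föllmer (see [11]).

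## 2. Preliminaries

The letter $C$ denotes absolute constants, and $u_\pm=\max(\pm u,0)$. The group $\mathbb G$ is $\mathbb T$ or $\{-1,1\}$, with Haar probability measure. A polynomial on $\mathbb G^U$ is a finite sum $F=\sum\hat F(\gamma)z^\gamma$, where $\gamma\in\mathbb N_0^U$ on the torus and $\gamma\in\{0,1\}^U$ on the cube. Its spectrum is $\{\gamma:\hat F(\gamma)\neq0\}$. Put $|\gamma|=\sum\gamma_i$ and $w(\gamma)=\sum\gamma_i^{2/3}$.

We write $H$ for Shannon entropy, $\mathrm{KL}$ for relative entropy, and $\mathrm{Ent}(\mu)=\int\mu\log\mu\ge0$ for a probability density $\mu$. The binary entropy satisfies $h_2(q)\le q\log(e/q)$. For probability measures $\mu\ll\rho$,
$$\mathbb E_\mu X\le \mathrm{KL}(\mu\|\rho)+\log\mathbb E_\rho e^X,\qquad \mathbb E_\mu\Big(\log\frac{d\mu}{d\rho}\Big)_-\le\frac1e.\tag{2.1}$$
The numbers $2^{-|\gamma|}$ sum to at most $1$ over the multi-indices with a given support. Hence a random multi-index satisfies
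$$H(\gamma\mid\operatorname{supp}\gamma)\le\mathbb E|\gamma|.\tag{2.2}$$

**Lemma 3.** *Let $F$ be a polynomial.*

*(a) $\|F\|_4^2\le\sum_\gamma|\hat F(\gamma)|^2\prod_i(1+8\gamma_i^{2/3})$. This also holds for Hilbert-valued $F$.*

*(b) If $\ell\ge2$, then $\|F\|_{p_\ell}^2\ge\sum_\gamma e^{-16w(\gamma)/\ell}|\hat F(\gamma)|^2$.*

*(c) If $\ell>0$, then $\|F\|_{p_\ell}^2\ge\sum_\gamma e^{-|\gamma|/\ell}|\hat F(\gamma)|^2$ on the torus, and $\|F\|_{p_\ell}^2\ge e^{-5\deg F/\ell}\|F\|_2^2$ on the cube.*

*Proof.* (a) In one variable write $F=a+g$ with $\int g=0$, and let $s=\|g\|_4$. Then
$$\|F\|_4^4\le|a|^4+6|a|^2s^2+4|a|s^3+s^4\le(|a|^2+4s^2)^2.$$
By Hausdorff–Young and Hölder, $s^2\le\|\hat g\|_{4/3}^2\le2\sum_r r^{2/3}|\hat g(r)|^2$. Minkowski's inequality extends the estimate to several variables and to Hilbert spaces.

(b) Let $c(\gamma)\le e^{8w(\gamma)}$ be the product in (a). The map $(g_\gamma)\mapsto\sum c(\gamma)^{-\zeta/2}g_\gamma z^\gamma$ is a contraction $\ell_2\to L^2$ for $\operatorname{Re}\zeta=0$ and $\ell_2\to L^4$ for $\operatorname{Re}\zeta=1$. Apply Stein interpolation at $\zeta=2/\ell$ and take adjoints.

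(c) On the torus use Weissler's inequality $\sum(p/2)^{|\gamma|}|\hat F(\gamma)|^2\le\|F\|_p^2$, valid for $0<p\le2$ [19, 3], and note that $2/p_\ell\le e^{1/\ell}$. On the cube, Hölder gives $\|F\|_2\le\|F\|_{p_\ell}(\|F\|_4/\|F\|_2)^{2/\ell}$, and (a) gives $\|F\|_4\le3^{\deg F}\|F\|_2$. ∎

**Lemma 4 (Shearer's inequality and pinning).** *Let $X=(X_s)$ be a finite family of finite-valued random variables, and let $Z$ be a random variable. Let $P$ contain each index independently with probability $\eta$, independently of $(X,Z)$. Put*
$$\Sigma=\eta^{-1}H(X_P\mid Z,P)-H(X\mid Z).$$
*Then $\Sigma\ge0$, and*
$$\sum_sH(X_s\mid Z,P,X_P)-H(X\mid Z,P,X_P)\le\Sigma.$$

*Proof.* Let $\phi(\eta)=H(X_P\mid Z,P)$. Its derivative is $\sum_sH(X_s\mid Z,P\setminus\{s\},X_{P\setminus\{s\}})$, which is nonincreasing in $\eta$. So $\phi$ is concave with $\phi(0)=0$, and both $\phi(1)$ and $\phi'(\eta)$ are at most $\phi(\eta)/\eta$. The left side of the second claim equals $(1-\eta)\phi'(\eta)-\phi(1)+\phi(\eta)$. ∎

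## 3. A Khinchine inequality for bounded polynomials

The next lemma says that a bounded polynomial and a polynomial with spread spectrum cannot overlap mainly on a very small set.

**Lemma 5.** *Let $R$ exceed a large absolute constant. Let $F,G$ be polynomials on $\mathbb G^n$ of degree at most $d$, with $\|F\|_\infty\le1$, $\|G\|_2=1$ and $\deg G\le\exp(R^{1/4}-1)$. Suppose that*
$$\sum_{\gamma:\ \operatorname{supp}\gamma\supset T}|\hat G(\gamma)|^2\le e^KR^{-|T|}\quad\text{for all }T\subset[n].\tag{3.1}$$
*Let $\delta=\|FG\|_1>0$, $\mu=|FG|/\delta$ and $\Delta=\log(\|F\|_2^2/\delta^2)$. Then*
$$\mathrm{Ent}(\mu)\le C\Big(\Delta+\frac{\log(1/\delta)}{\log R}+\frac{d+K}{(\log R)^{1/4}}\Big).$$

*Proof.* Let $\rho=|G|^2$ and $\kappa=\mathrm{KL}(\mu\|\rho)$. Jensen's inequality gives $\kappa\le\log\int\mu^2/\rho\le\Delta$. Hence
$$\mathbb E_\mu X\le\Delta+\log\mathbb E_\rho e^X.\tag{3.2}$$
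Since $|F|^2=\delta^2\mu^2/\rho$ holds $\mu$-almost everywhere,
$$\mathbb E_\mu\log|F|^2=\log\delta^2+\kappa+\mathrm{Ent}(\mu).\tag{3.3}$$

For $P\subset[n]$ write $G=\sum_\gamma G_\gamma(z_P)z^\gamma$, with $\gamma$ supported off $P$. The marginal density of $z_P$ under $\rho$ is $\rho_P=\sum|G_\gamma|^2$. Define
$$\langle\psi\rangle_P=\sum_\gamma\psi(\gamma)\frac{|G_\gamma(z_P)|^2}{\rho_P(z_P)},\qquad L_P=\{i\notin P:\langle\gamma_i\rangle_P>R^{-1/2}\}.$$
The set $L_P$ depends on $z_P$, and $|L_P|\le dR^{1/2}$.

Order the variables by independent uniform times $\theta_i\in[0,1]$, independent of $z$. Put $P(s)=\{j:\theta_j<s\}$ and $\varepsilon=1/\log R$. Call $i$ *late* if $\theta_i\ge1-\varepsilon$. Otherwise call it *heavy* if $i\in L_{P(\theta_i)}$, and *light* if not. Given the times, the type of $i$ depends only on earlier coordinates.

Let $\rho_i$ be the conditional density under $\rho$ of $z_i$ given the earlier coordinates. It has the form
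$$\rho_i(u)=\Big\|\sum_jg_ju^j\Big\|^2,\qquad\|g_j\|^2=\langle\mathbf 1_{\gamma_i=j}\rangle_{P(\theta_i)},$$
for vectors $g_j$ in a Hilbert space. Below, $\mathbb E$ averages over the times and over $z\sim\mu$. For each type, let $\mathcal E_{\rm type}$ be the expectation of $\sum\log\rho_i(z_i)$ over the indices of that type. Since $\rho=\prod\rho_i(z_i)$,
$$\mathrm{Ent}(\mu)=\kappa+\mathcal E_{\rm late}+\mathcal E_{\rm heavy}+\mathcal E_{\rm light}.\tag{3.4}$$

*Late variables.* Let $P=P(1-\varepsilon)$. By Cauchy–Schwarz and Lemma 3(a),
$$\mathbb E_\rho\sqrt{\rho/\rho_P}=\int\frac{\|G(z_P,\cdot)\|_3^3}{\|G(z_P,\cdot)\|_2}\,dz_P\le\int\|G(z_P,\cdot)\|_4^2\,dz_P\le\sum_\gamma|\hat G(\gamma)|^2\prod_{i\notin P}(1+8\gamma_i).$$
The average over the times is at most $e^{8\varepsilon d}$. So (3.2) gives $\mathcal E_{\rm late}\le2\Delta+16\varepsilon d$.

*Heavy variables.* Fix $P$ and put $M(\gamma)=|\operatorname{supp}\gamma\cap L_P|$. For each $z_P$, (3.1) gives
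$$\sum_\gamma\|G_\gamma\|_2^2R^{M(\gamma)/2}\le\sum_{T\subset L_P}R^{|T|/2}e^KR^{-|T|}\le e^{K+d}.$$
Lemma 3(a) gives $\|G_\gamma\|_4^2\le9^d\|G_\gamma\|_2^2$. By Jensen and Cauchy–Schwarz,
$$\mathbb E_\rho R^{\langle M\rangle_P/4}\le\sum_\gamma\int|G_\gamma|^2R^{M(\gamma)/4}\le9^d\sum_\gamma\|G_\gamma\|_2^2\Big(\int R^{M(\gamma)/2}\Big)^{1/2}\le e^{K+3d}.$$
Thus $\mathbb E_\mu\langle M\rangle_P\le4(\Delta+K+3d)/\log R$ by (3.2). Hölder's inequality now gives
$$\mathbb E_\mu\sum_{i\in L_P}\langle\gamma_i^{2/3}\rangle_P\le d^{2/3}\big(\mathbb E_\mu\langle M\rangle_P\big)^{1/3}\le\frac{C(\Delta+K+d)}{(\log R)^{1/3}}.$$

The product of $\rho_i(z_i)/\int\rho_i^2$ over heavy $i$ has $\rho$-mean $1$, by successive conditioning. Also $\log\int\rho_i^2\le16\langle\gamma_i^{2/3}\rangle_{P(\theta_i)}$ by Lemma 3(a). Apply (3.2) and condition on $\theta_i=s$ to get
$$\mathcal E_{\rm heavy}\le\Delta+16\int_0^{1-\varepsilon}\mathbb E\sum_{i\in L_{P(s)}}\langle\gamma_i^{2/3}\rangle_{P(s)}\frac{ds}{1-s}\le\Delta+\frac{C(\Delta+K+d)}{(\log R)^{1/4}}.$$

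*Light variables.* If $i$ is light, then
$$\sum_{j\ge1}\|g_j\|\le\Big(R^{-1/2}\sum_{1\le j\le\deg G}\frac1j\Big)^{1/2}\le R^{-1/8}.$$
Hence $|\rho_i-1|\le\tau:=3R^{-1/8}$ everywhere. Put $\chi_i=\int(\rho_i-1)^2$. Since $\tau$ is small, Taylor's formula gives $\int\sqrt{\rho_i}\le1-\chi_i/9$. So the product of $\rho_i(z_i)^{-1/2}e^{\chi_i/9}$ over light $i$ has $\rho$-mean at most $1$. By (3.2),
$$\tfrac19\,\mathbb E\sum_{\rm light}\chi_i\le\tfrac12\mathcal E_{\rm light}+\Delta.\tag{3.5}$$

Let $r_i=1-(1-\tau)/\rho_i(z_i)\in[0,2\tau]$ for light $i$, and $r_i=0$ otherwise. For $\zeta\in\mathbb C$ define
$$F_\zeta(z)=\sum_\gamma\hat F(\gamma)z^\gamma\prod_{i\in\operatorname{supp}\gamma}(1-\zeta r_i),\qquad h(\zeta)=\mathbb E\log|F_\zeta(z)|^2.$$
As $F_\zeta(z)$ is a polynomial in $\zeta$ of degree at most $d$, the function $h$ is subharmonic. We bound it on a large disc and on a short segment.

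Put $r=1/(2\tau)$. For $\zeta\in[0,r]$, obtain $z'$ from $z$ by independently replacing each $z_i$, with probability $\zeta r_i$, by a uniform element of $\mathbb G$. Let $\mathbb E'$ average over this resampling. Then $F_\zeta(z)=\mathbb E'F(z')$, so $|F_\zeta(z)|\le1$ on $[0,r]$.

By Bernstein's lemma, a polynomial of degree at most $d$ bounded by $1$ on $[-1,1]$ is bounded by $|u+\sqrt{u^2-1}|^d$ at $u\in\mathbb C$, with the branch of modulus at least $1$. Hence $|F_\zeta(z)|\le7^d$ for $|\zeta|\le r$. Since $h(0)\ge\log\delta^2$ by (3.3),
$$h(\zeta)-h(0)\le4d+2\log(1/\delta)\qquad(|\zeta|\le r).\tag{3.6}$$

Now let $\zeta\in I=[2/3,4/3]$, and fix the times. Suppose $z\sim\rho$. Given the earlier coordinates of $z$ and $z'$, the coordinate $z_i'$ has density
$$\sigma_i=\rho_i-\zeta(\rho_i-1+\tau)+\zeta\tau=1+(1-\zeta)(\rho_i-1)$$
if $i$ is light, and $\sigma_i=\rho_i$ otherwise. Put $\Pi=\prod\sigma_i(z_i')$. Integrating out the coordinates from last to first gives
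$$\mathbb E_\rho\mathbb E'\big[|F(z')|^2/\Pi\big]\le\|F\|_2^2.$$
By Cauchy–Schwarz,
$$|F_\zeta(z)|^2\le\mathbb E'\big[|F(z')|^2/\Pi\big]\cdot\prod_{\rm light}\mathbb E'\sigma_i(z_i')\cdot\prod_{\text{not light}}\rho_i(z_i).$$
For light $i$, the conditional $\rho$-mean of $\mathbb E'\sigma_i(z_i')$ given the earlier coordinates is $\int\sigma_i^2=1+(1-\zeta)^2\chi_i\le e^{\chi_i/9}$. Take logarithms and apply (3.2) to the first factor, and to the second factor divided by $\prod_{\rm light}e^{\chi_i/9}$. This gives
$$h(\zeta)\le\log\|F\|_2^2+2\Delta+\tfrac19\mathbb E\sum_{\rm light}\chi_i+\mathcal E_{\rm heavy}+\mathcal E_{\rm late}.$$
Together with (3.3)–(3.5), we obtain
$$h(\zeta)-h(0)\le4\Delta-\tfrac12\mathcal E_{\rm light}\qquad(\zeta\in I).\tag{3.7}$$

The Green function of $\mathbb C\setminus I$ is $g(\zeta)=\log|u+\sqrt{u^2-1}|$, where $u=3(\zeta-1)$. The ellipse $\{g=\log r\}$ lies in the disc $|\zeta|\le r$. Put $\vartheta=g(0)/\log r\le C/\log R$. The maximum principle between $I$ and this ellipse, evaluated at $0$, gives
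$$0\le(1-\vartheta)\big(4\Delta-\tfrac12\mathcal E_{\rm light}\big)+\vartheta\big(4d+2\log(1/\delta)\big).$$
Hence $\mathcal E_{\rm light}\le8\Delta+C(d+\log(1/\delta))/\log R$. Insert the three estimates in (3.4). ∎

Let $\|F\|_\infty\le1$, and let $\nu$ be a probability measure on the spectrum of $F$. Define
$$\mathcal D=\sum_\gamma\nu(\gamma)\log\frac{\nu(\gamma)}{|\hat F(\gamma)|^2}\ge0,\qquad\Xi_\ell=-\log\|F\|_{p_\ell}^2-\mathcal D.$$
If $\nu$ is proportional to $|\hat F|^2$, then $e^{\Xi_\ell/2}$ is the Khinchine ratio $\|F\|_2/\|F\|_{p_\ell}$.

Call $d$ a *degree bound* if $d\ge\mathbb E_\nu|\gamma|$ on the torus, or $d\ge\deg F$ on the cube. Lemma 3(c) and Jensen's inequality give the classical estimate
$$\ell\,\Xi_\ell\le5d\qquad(\ell>0).\tag{3.8}$$
For spread measures we replace $5$ by a small number.

**Proposition 6.** *Let $\eta>0$ be smaller than a suitable absolute constant. Assume $\log R\ge\eta^{-36}$, $\ell\ge\eta^{-7}$ and $\deg F\le\exp(R^{1/4}-1)$. Let $d$ be a degree bound with $d^2\ge\mathbb E_\nu|\operatorname{supp}\gamma|^2$. Let $\bar\nu$ be the law of $\operatorname{supp}\gamma$, and let $Q$ be the law of a random set with independent inclusion probabilities at most $1/R$. Then, with $K=\mathrm{KL}(\bar\nu\|Q)$,*
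$$\ell\,\Xi_\ell\le C\Big(\ell+\eta d+\eta^3K+\frac{\mathcal D}{\log R}\Big).$$

*Proof.* We may assume $K<\infty$ and $\Xi_\ell\ge0$, so that $\|F\|_{p_\ell}^2\le e^{-\mathcal D}$. Put $d_1=\lceil\eta^{-6}(d+1)\rceil$ and $K_1=\eta^{-6}(K+1)$, and let
$$E=\{\gamma:\ |\gamma|\le d_1,\ \ \bar\nu(\operatorname{supp}\gamma)\le e^{K_1}Q(\operatorname{supp}\gamma)\}.$$
Markov's inequality and (2.1) give $\nu(E^c)\le2\eta^6$. Since $w(\gamma)\le|\gamma|^{2/3}|\operatorname{supp}\gamma|^{1/3}$, Hölder's inequality with exponents $3/2,6,6$ gives $\mathbb E_\nu[w\mathbf 1_{E^c}]\le2\eta d$.

Let $L=\log(\nu/|\hat F|^2)$. Lemma 3(b) gives $\mathbb E_\nu e^{\mathcal D-L-16w/\ell}\le1$, so
$$\mathbb E_\nu[(\mathcal D-L)\mathbf 1_{E^c}]\le1+32\eta d/\ell.$$
As $\mathbb E_\nu L=\mathcal D$, it follows that $\mathbb E_\nu[L\mid E]\le\mathcal D+2+64\eta d/\ell$.

Define $G$ by $\hat G(\gamma)=\sqrt{\nu(\gamma\mid E)}\,\hat F(\gamma)/|\hat F(\gamma)|$. It satisfies (3.1) with $K_1+1$ in place of $K$, and
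$$\langle F,G\rangle=\nu(E)^{1/2}\,\mathbb E_\nu[e^{-L/2}\mid E]\ge\tfrac12e^{-\mathbb E_\nu[L\mid E]/2}.$$

On the cube let $\tilde F=F/3$. On the torus let $\tilde F(z)=\frac13\int_{\mathbb T}F(uz)\mathcal V(u)\,du$, where $\mathcal V$ is the de la Vallée Poussin kernel. It has $\|\mathcal V\|_1\le3$, and its Fourier coefficients equal $1$ up to order $d_1$ and vanish beyond $2d_1$. In both cases $\deg\tilde F\le2d_1$, $\|\tilde F\|_p\le\|F\|_p$ for $p\ge1$, and $\langle\tilde F,G\rangle=\langle F,G\rangle/3$.

Apply Lemma 5 to $\tilde F$ and $G$. We have
$$\log(1/\delta^2)\le\mathcal D+C+C\eta d/\ell.$$
Lemma 3(b) gives $\|\tilde F\|_2^2\le e^{32d_1/\ell-\mathcal D}$, so $\Delta\le C(1+\eta d)$. Therefore
$$\mathrm{Ent}(\mu)\le C(1+\eta d+\eta^3K+\mathcal D/\log R).$$
Finally, (2.1) and (3.3) give
$$\log\|F\|_{p_\ell}^2\ge\mathbb E_\mu\log|\tilde F|^2-(1+1/\ell)\mathrm{Ent}(\mu)\ge\log\delta^2-\mathrm{Ent}(\mu)/\ell.$$
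The last three displays prove the claim. ∎

## 4. Random restrictions

Fix $f=\sum a_\alpha z^\alpha$ on $\mathbb G^n$ with $\|f\|_\infty\le1$. We treat two cases together.

* **(P)** $\mathbb G=\mathbb T$ and $\deg f\le m$. A *site* is a single variable.
* **(M)** $\mathbb G=\{-1,1\}$ and $f$ is a real $m$-linear form. A *site* is one of its $m$ blocks of variables.

In both cases a monomial of $f$ contains at most one variable from each site.

We may assume that $m$ is large. Put $\eta=(\log m)^{-1/40}$, and let $N$ be the largest integer with $\eta^Nm\ge\eta^{-8}$. Then
$$N\asymp\frac{\log m}{\log\log m},\qquad\eta^Nm\le N.$$
Fix $t\ge N$ and put $R=e^{t/2}$. Then $\log R\ge\eta^{-36}$ and $m\le\exp(R^{1/4}-1)$.

Call $\alpha$ *wide* if $|\operatorname{supp}\alpha|>m/2$, and *narrow* otherwise. Let $\alpha$ be a random element of the spectrum of $f$ that is either always wide or always narrow. Put $b=1/t$ in the first case and $b=1/2$ in the second.

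### States

For $V\subset[n]$ write $f=\sum_\beta f_\beta(z_{V^c})z_V^\beta$. A *state of size* $k\in[1,m]$ is a random pair $Y=(\omega,z)$, defined jointly with $\alpha$, with the following properties.

1. The variable $\omega$ is finite-valued and independent of $\alpha$. It determines a union of sites $V$ that contains each site independently with probability $k/m$.
2. The point $z$ lies in $\mathbb G^{V^c}$. Given $\omega$, the pair $(\alpha_V,z)$ has a density $\pi$ with respect to counting measure times Haar measure.
3. The variable $\Lambda=\log\big(\pi(\alpha_V,z)/|f_{\alpha_V}(z)|^2\big)$ is integrable.

The variables in $V$ are *free*, and the others are *frozen* at $z$.

Let $\xi\subset[n]$ contain each variable independently with probability $e^{-t}$, independently of everything else. Put $A=\operatorname{supp}\alpha\cap V$ and $A^+=A\cup(\xi\cap V)$. Define
$$\mathsf H(X\mid Z)=(1-\eta)H(X\mid Z,A^+)+\eta H(X\mid Z).$$
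Conditioning on $A^+$ will make the entropy carried by influential variables negligible. Also define
$$W=b+|A|/k,\qquad\Gamma(u)=\max\{u/2,\ u-2t,\ 2u-18t\}.$$
The function $\Gamma$ is convex, has slopes in $[1/2,2]$, and equals $u-2t$ on $[4t,16t]$. The *entropy* and the *cost* of the state are
$$x=\frac{\mathsf H(A\mid Y)}{k}+(1-\eta)t,\qquad y=\mathbb E[W\,\Gamma(\Lambda)].$$

We record three facts. First, independence of the sites gives
$$\mathbb E|\alpha_V|\le k,\qquad\mathbb E|A|^2\le\mathbb E\big[|A|\,|\alpha_V|\big]\le2k^2,\qquad\mathbb EW^2\le4.\tag{4.1}$$
Second, Parseval's identity gives $\mathbb Ee^{-\Lambda}\le1$, hence $\mathbb E\Lambda_-^2\le2$. As $\Lambda_+\le2\Gamma(\Lambda)+\Lambda_-$, we get
$$\mathbb E\Lambda\ge0,\qquad\mathbb E[W\Lambda_+]\le2y+3.\tag{4.2}$$
Third, given $(A,Y)$, the law of $A^+$ has relative entropy $t|A|$ with respect to that of $\xi\cap V$. So the mutual information $I(A;A^+\mid Y)$ is at most $tk$, and
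$$H(A\mid Y)\le kx.\tag{4.3}$$
Note also that $x\ge t/2$ and $y\ge-2$, so $(x+y)/t\ge1/3$.

### Freezing a set of variables

Let $U$ be a set of free variables. The *retained data* $\mathcal R$ consist of $\omega$, the frozen values and $\alpha_{V\setminus U}$. They determine a polynomial $F$ on $\mathbb G^U$, namely the coefficient in $f(z,\cdot)$ of the monomial with exponent $\alpha_{V\setminus U}$. It satisfies $\|F\|_\infty\le1$ and $\hat F(\alpha_U)=f_{\alpha_V}(z)$.

Let $\nu$ be the law of $\alpha_U$ given $\mathcal R$. Then $\pi=\pi^-\nu(\alpha_U)$, where $\pi^-$ is the density of $(\alpha_{V\setminus U},z)$ given $\omega$.

Let $\ell>0$ be determined by $\mathcal R$ and bounded away from $0$ and $\infty$. To *freeze $U$ with parameter $\ell$* is to draw $z_U$ with density
$$\mu=|F|^{p_\ell}/\|F\|_{p_\ell}^{p_\ell},$$
independently of everything else given $\mathcal R$. The new value of $\Lambda$ is $\Lambda'=\log(\pi^-\mu(z_U)/|F(z_U)|^2)$. Put $\mathcal I=\mathbb E\,\mathrm{Ent}(\mu)$.

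In the intermediate stages of Section 5, the sets $V$ and $U$ also depend on the initially frozen values and on $\alpha_P$. Here $P\subset V\setminus U$ is determined by $\omega$. For fixed values of these data the sets are fixed. The definitions therefore apply unchanged, and Parseval's identity in the remaining variables still gives $\mathbb Ee^{-\Lambda'}\le1$.

**Lemma 7.** *With $\Xi_\ell$ defined from $F$ and $\nu$,*
$$\mathbb E[2\ell\,\Gamma(\Lambda')]+\mathcal I\le\mathbb E[2\ell\,\Gamma(\Lambda)]+4\,\mathbb E(\ell\,\Xi_\ell)_++2.\tag{4.4}$$
*Let $X,Z$ be random variables defined before $z_U$ is drawn. If $X$ is finite-valued and $Z$ determines $U$, then*
$$H(X\mid Z,z_U)\ge H(X\mid Z)-\mathcal I.\tag{4.5}$$

*Proof.* We have $\mathbb E[\Lambda\mid\mathcal R]=\log\pi^-+\mathcal D$ and $\log|F|^2=(1+1/\ell)\log\mu+\log\|F\|_{p_\ell}^2$. Thus
$$\Lambda'=\mathbb E[\Lambda\mid\mathcal R]+\Xi_\ell-\ell^{-1}\log\mu(z_U).$$
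By convexity and the bounds on the slopes of $\Gamma$,
$$\Gamma(\Lambda')\le\mathbb E[\Gamma(\Lambda)\mid\mathcal R]+2(\Xi_\ell)_+-\frac{(\log\mu)_+}{2\ell}+\frac{2(\log\mu)_-}{\ell}.$$
Multiply by $2\ell$, take expectations and use (2.1). This proves (4.4), and shows that $\Lambda'$ is integrable.

The mutual information $I(X;z_U\mid Z)$ is at most the expected relative entropy, with respect to Haar measure, of the law of $z_U$ given all earlier variables. That quantity is $\mathcal I$, which proves (4.5). ∎

Let $\bar U\supset U$ be a union of sites determined by $\omega$. Then $\mathbb E[|\alpha_{\bar U}|\mid\mathcal R]$ is a degree bound, since in case (M) it equals the number of blocks in $\bar U$. So (3.8) gives
$$\ell\,\Xi_\ell\le5\,\mathbb E\big[|\alpha_{\bar U}|\ \big|\ \mathcal R\big].\tag{4.6}$$

## 5. Reducing the degree at constant cost

**Proposition 8.** *Consider a state of size $k$ with $k':=\eta k\ge\eta^{-8}$. There is a state of size $k'$ whose entropy $x'$ and cost $y'$ satisfy*
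$$x'-\lambda y'\ge x-\lambda y-C_1\frac{x+y}{t}\qquad\text{for all }\lambda\in[1,2],$$
*where $C_1$ is an absolute constant.*

*Proof.* Independently place each site of $V$ in a set $S$ with probability $\eta$, in a set $P$ with probability $\eta$, and in neither otherwise. Add $(P,S)$ to $\omega$; this does not change $\Lambda$. We keep the notation $Y$ and $\mathsf H$ for the original state.

The new free set will be $S$. Put $A'=A\cap S$ and $W'=b+|A'|/k'$. Averaging over $S$ gives $\mathbb E[W'\Gamma(\Lambda)]=y$. The new state conditions only on $A^+\cap S$, so we may use $\mathsf H$ to bound its entropy from below.

Define
$$\Sigma_0=\eta^{-1}H(A\cap P\mid Y,P)-H(A\mid Y),\qquad\Sigma=\eta^{-1}\mathsf H(A\cap P\mid Y,P)-\mathsf H(A\mid Y).$$
Apply Lemma 4 to the intersections of $A$ with the sites of $V$, both with and without conditioning on $A^+$. It gives $0\le\eta\Sigma_0\le\Sigma$.

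**Case 1: $\Sigma\ge44k/\eta$.** Freeze $V\setminus S$ with $2\ell=k'W'$. The sets $S$ and $P$ have the same law, so Lemma 7 and (4.6) give
$$x'\ge x+\Sigma/k-\mathcal I/k',\qquad y'+\mathcal I/k'\le y+22/\eta.$$
Hence $x'-\lambda y'\ge x-\lambda y$.

**Case 2: $\Sigma<44k/\eta$.** Now $\Sigma_0\le44k/\eta^2$. Put $Y_1=(Y,P,A\cap P)$ and
$$q_i=\mathbb P(i\in A\mid Y_1),\qquad J=\{i\in V\setminus P:\ q_i>1/R\}.$$
Then $\mathbb E|J|\le kR$. We freeze, in this order,
$$U_1=J\setminus S,\qquad U_2=V\setminus(P\cup S\cup J),\qquad U_3=P.$$
Let $\mathcal R_j$, $\mathcal I_j$ and $\Lambda_j$ be the retained data, the information and the new value of $\Lambda$ at stage $j$. Put $y_j=\mathbb E[W'\Gamma(\Lambda_j)]$, so that $y_3=y'$.

*Stage 1.* In case (P) let $\bar J=J$. In case (M) let $\bar J$ be the union of the blocks that meet $A\cap J$. Given $Y_1$, the set $\bar J$ is determined by either of $A\cap J$ and $A\setminus J$. Put $S_0=S\cap\bar J$, $\eta'=\eta/(1-\eta)$ and
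$$W_1=\mathbb E[W'\mid\alpha,Y,P,S_0]=b+\frac{|A\cap S_0|+\eta'|A\setminus(P\cup\bar J)|}{k'}.$$
This is determined by $\mathcal R_1$. Freeze $U_1$ with $2\ell=kW_1/3$.

The objects $F$, $\pi^-$ and $\ell$ depend on $S$ only through $S_0$. In case (P) this is immediate. In case (M), prescribing the retained monomial means prescribing $\alpha_V$ outside $\bar J\setminus S_0$ and requiring it to use a variable of $J$ in each block of $\bar J\setminus S_0$. This condition does not involve $S\setminus\bar J$. In both cases $F$ involves only the variables in $U_1'=(J\cap\bar J)\setminus S_0$.

We may therefore generate the variables in the following order. First choose $(\alpha,Y,P,S_0)$. Next choose $z_{U_1'}$, which determines $\Lambda_1$. Then put each site of $V\setminus(P\cup\bar J)$ in $S$ independently with probability $\eta'$. Finally give independent uniform values to the variables in $U_1\setminus U_1'$.

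In particular $y_1=\mathbb E[W_1\Gamma(\Lambda_1)]$ and $y=\mathbb E[W_1\Gamma(\Lambda)]$. So (4.4) and (4.6) give
$$y_1+3\mathcal I_1/k\le y+C.\tag{5.1}$$

*The entropy of the new state.* Given $Y_1$ and $A^+$, the set $A\cap J$ is determined by $(\xi\cap J)\setminus A$. Hence
$$H(A\cap J\mid Y_1,A^+)\le\mathbb E|J|\,h_2(e^{-t})\le k.$$
Let $Z=(Y_1,A^+,A\cap J,S_0,z_{U_1'})$. Given $(Y_1,A\cap J)$, the set $S_0$ is independent of $(A,A^+)$. Since $\mu$ involves only the variables in $U_1'$, (4.5) applies to $z_{U_1'}$. Thus
$$H(A\mid Z)\ge H(A\mid Y_1,A^+)-k-\mathcal I_1.$$
Given $Z$, the set $A$ is known on $P\cup\bar J$, and $S$ samples the other sites independently of $A$. Lemma 4 yields
$$H(A'\mid Y_1,S,z_{U_1},A^+)\ge H(A'\mid Z,S)\ge\eta'\big(H(A\mid Y_1,A^+)-k-\mathcal I_1\big).$$
The factor $\eta'$ in front of $\mathcal I_1$ is the reason for freezing $U_1$ first. Without $A^+$, Lemma 4 and (4.5) give
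$$H(A'\mid Y_1,S,z_{U_1})\ge\eta'H(A\mid Y_1)-\mathcal I_1.$$
Combining the two bounds with weights $1-\eta$ and $\eta$,
$$\mathsf H(A'\mid Y_1,S,z_{U_1})\ge\eta'\,\mathsf H(A\mid Y_1)-\eta k-2\eta\mathcal I_1.$$
By the chain rule, $\mathsf H(A\mid Y_1)=(1-\eta)\mathsf H(A\mid Y)-\eta\Sigma$. Apply (4.5) at stages 2 and 3, and then drop $A\cap P$ from the conditioning. We obtain
$$x'\ge x-C-\mathcal J,\qquad\text{where }\mathcal J=\frac{2\mathcal I_1}{k}+\frac{\mathcal I_2+\mathcal I_3}{k'}.\tag{5.2}$$

*Stage 2.* Freeze $U_2$ with $2\ell=k'W'$. Here $\mathcal R_2=(Y,P,S,\alpha_{P\cup S},z_{U_1})$. On the event $\mathcal G=\{W'\ge1/4\}$ we have $\ell\ge\eta^{-7}$. There we apply Proposition 6, with inclusion probabilities $(q_i)_{i\in U_2}$ and
$$d=\mathbb E\big[|\alpha_V|\ \big|\ \mathcal R_2\big]+\mathbb E\big[|A|^2\ \big|\ \mathcal R_2\big]^{1/2}.$$
By (4.1), $\mathbb Ed\le3k$ and $\mathbb E\ell\le k'$. It remains to estimate $K$ and $\mathcal D$.

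We have $\mathbb EK=\mathbb E\sum_{i\in U_2}h_2(q_i)-H(A\cap U_2\mid\mathcal R_2)$. By (4.5), (2.2) and subadditivity,
$$\begin{aligned}H(A\cap U_2\mid\mathcal R_2)&\ge H(A\cap U_2\mid Y_1,S,A\setminus U_2)-k-\mathcal I_1\\&\ge H(A\mid Y_1)-\mathbb E\sum_{i\in V\setminus(P\cup U_2)}h_2(q_i)-k-\mathcal I_1.\end{aligned}$$
The set $A$ has at most one element in each site $s$, so
$$\mathbb E\sum_{i\in V\setminus P}h_2(q_i)\le\sum_sH(A\cap s\mid Y_1)+k.$$
The second part of Lemma 4 now gives
$$\mathbb EK\le\Sigma_0+2k+\mathcal I_1\le Ck/\eta^2+\mathcal I_1.$$

Next, $\mathcal D=\mathbb E[\Lambda_1\mid\mathcal R_2]-\log\pi^-$. As in (4.2), $\mathbb E[(\Lambda_1)_+\mathbf 1_{\mathcal G}]\le8y_1+12$, and this is at most $8y+C$ by (5.1). The density $\pi^-$ is the product of the density of $z$, the conditional probability of $\alpha_{P\cup S}$, and the conditional density of $z_{U_1}$. By (2.1), (2.2) and (4.3),
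$$\mathbb E(\log\pi^-)_-\le1+H(\alpha_{P\cup S}\mid Y,P,S)\le1+2k'+2\eta\big(H(A\mid Y)+\Sigma_0\big)\le Ck'x.$$
The last step uses $\eta^{-2}\le x$. Thus $\mathbb E[\mathcal D\mathbf 1_{\mathcal G}]\le Ck'(x+y)$.

Off $\mathcal G$ we use (4.6) with $\bar U=V$. The event $\mathcal G^c$ can occur only in the wide case, and it forces $|A'|<k'/4$. Condition on $\alpha$ and on $i\in V$, for a fixed $i\in\operatorname{supp}\alpha$. Then $|A'\setminus\{i\}|$ is binomial, with mean at least $k'/3$ and variance at most $k'$. By Chebyshev's inequality, $\mathcal G^c$ has conditional probability at most $144/k'$. Summing over $i$ with weights $\alpha_i$ gives
$$\mathbb E[|\alpha_V|\mathbf 1_{\mathcal G^c}]\le144k/k'\le k'.$$

Altogether,
$$\mathbb E(\ell\,\Xi_\ell)_+\le Ck'\frac{x+y}{t}+C\eta^3\mathcal I_1.$$
Since $\eta$ is small, (4.4) gives
$$y_2+\frac{\mathcal I_2}{k'}\le y_1+C\frac{x+y}{t}+\frac{\mathcal I_1}{k}.\tag{5.3}$$

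*Stage 3.* The free set is now $P\cup S$, which does not depend on $\alpha$. Freeze $P$ with $2\ell=k'W'$. The result is a state of size $k'$. Since $\mathbb E|\alpha_P|\le k'$, (4.4) and (4.6) give
$$y'+\mathcal I_3/k'\le y_2+C.\tag{5.4}$$

Adding (5.1), (5.3) and (5.4), we get $y'+\mathcal J\le y+C(x+y)/t$. Together with (5.2) and $\mathcal J\ge0$, this proves the proposition. ∎

## 6. Estimating a state directly

For a union of sites $V$, a point $z\in\mathbb G^{V^c}$ and $i\in V$, put
$$v_i=\Big(\sum_{\beta:\ \beta_i>0}e^{-6|\beta|}|f_\beta(z)|^2\Big)^{1/2}.$$
We claim that
$$\sum_{i\in V}v_i\le1.\tag{6.1}$$
Let $g=f(z,\cdot)$. In case (P), Cauchy's estimate gives $\sum_i|\partial_ig(u/2)|\le2$ for $u\in\mathbb T^V$. Lemma 3(c) with $\ell=1$ gives $\|(\partial_ig)(\cdot/2)\|_1\ge2v_i$. In case (M), $g$ is $d$-linear for some $d$, and $\sum_i|\partial_ig|\le d$. Lemma 3(c) gives $v_i\le e^{-d/2}\|\partial_ig\|_1$. In both cases (6.1) follows by integration.

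Let $V$ contain each site independently with probability $k/m$, and define
$$\Theta_k(t)^2=\mathbb E_V\int\Big(\sum_iv_i\,\mathbf 1\{e^{-19t}\le v_i\le e^{-t}\}\Big)^2dz.$$
This depends only on $f$, $k$ and $t$. If $t$ runs through a sequence $t_j=2^jt_0$, each $v_i$ is counted at most five times. When $k=m$, there is no averaging over $V$ or $z$. So (6.1) gives
$$\sum_j\Theta_k(t_j)^2\le25,\qquad\sum_j\Theta_m(t_j)\le5.\tag{6.2}$$

**Proposition 9.** *Every state of size $k$ satisfies*
$$x-y-2t\le2\log\big(\Theta_k(t)+e^{-t/2}\big)+Ck.$$

*Proof.* Now let $q_i=\mathbb P(i\in A\mid Y)$ and $s_i=\log(1/q_i)$. Write $\mathbb E^*X=k^{-1}\mathbb E\sum_{i\in A}X_i$. This is integration against a measure of total mass $\sigma\le1$.

Given $Y$, the indicator of $i\in A$ has entropy at most $q_i(s_i+1)$. Its entropy conditional on the indicator of $i\in A^+$ is at most
$$q_i\log\frac{e(q_i+e^{-t})}{q_i}\le q_i\big((s_i-t)_++2\big).$$
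Moreover $\eta s+(1-\eta)(s-t)_+\le\max(s,t)-(1-\eta)t$. Subadditivity therefore gives
$$x\le\mathbb E^*\max(s,t)+(1-\sigma)t+2.$$
Also $y\ge\mathbb E^*\Gamma(\Lambda)$ by (4.2), and $\mathbb E^*|\alpha_V|\le2k$ by (4.1). Hence
$$x-y-2t\le\mathbb E^*X-(1-\sigma)t+Ck,\tag{6.3}$$
where $X=\max(s,t)-2t-\Gamma(\Lambda)-6|\alpha_V|$.

Put $u=s-\Lambda-6|\alpha_V|$. Let $\pi_0(z)$ be the density of $z$ given $\omega$, so that $\sum_{\beta:\beta_i>0}\pi(\beta,z)=q_i\pi_0(z)$. Let $E$ be an event depending on $(Y,\alpha_V,i)$. Cauchy–Schwarz in $\beta$ gives
$$\mathbb E^*[e^{u/2}\mathbf 1_E]\le\frac1k\,\mathbb E_\omega\int\sqrt{\pi_0}\,\sum_i\tilde v_i\,dz,\tag{6.4}$$
where $\tilde v_i\le v_i$ is defined like $v_i$, with the sum restricted to $E$. In particular $\mathbb E^*e^{u/2}\le1$ by (6.1), so $\mathbb E^*u_+\le2$.

Take $E=\{t\le s\le18t,\ 2t\le\Lambda\le17t\}$. Then $\tilde v_i^2\le e^{-2t}q_i\pi_0$, and $\tilde v_i=0$ unless $e^{-18t}\le q_i\le e^{-t}$. Split the sum in (6.4) into three parts.

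* At most $e^t$ indices have $v_i>e^{-t}$. Each has $\tilde v_i\le e^{-3t/2}\sqrt{\pi_0}$, so they contribute at most $e^{-t/2}$.
* If $v_i<e^{-19t}$, then $\tilde v_i\le e^{-t}q_i$. By Cauchy–Schwarz and (4.1), these indices contribute at most $2e^{-t}$.
* The remaining indices contribute at most $\Theta_k(t)$, by Cauchy–Schwarz.

Thus $\mathbb E^*[e^{u/2}\mathbf 1_E]\le\Theta_k(t)+3e^{-t/2}$.

Define
$$X'=\begin{cases}-t-\Lambda/2,&s<t,\\ u-t,&s\ge t\text{ and }\Lambda\notin[2t,17t],\\ u,&\text{on }E,\\ -t,&s>18t\text{ and }\Lambda\in[2t,17t].\end{cases}$$
In the first three cases $X\le X'$, by the definition of $\Gamma$. In the last case $X\le u$ and $t\le u+6|\alpha_V|$, so $X\le X'+2u_++6|\alpha_V|$. Hence $\mathbb E^*X\le\mathbb E^*X'+Ck$.

By Cauchy–Schwarz, (4.1) and $\mathbb Ee^{-\Lambda}\le1$, we have $\mathbb E^*e^{-\Lambda/4}\le2$. Therefore $\mathbb E^*e^{X'/2}\le\Theta_k(t)+7e^{-t/2}$. Jensen's inequality gives
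$$\mathbb E^*X'-(1-\sigma)t\le2\log\big(\mathbb E^*e^{X'/2}+(1-\sigma)e^{-t/2}\big).$$
Insert these bounds in (6.3). ∎

## 7. Proof of Theorem 1

Let $p=p_m$, $t_0=C_0N$ and $t_j=2^jt_0$, where $C_0$ is a large absolute constant. The nonzero coefficients with $|a_\alpha|^{p-2}<e^{6t_0}$ satisfy
$$\sum|a_\alpha|^p\le e^{6t_0}\sum|a_\alpha|^2\le e^{6t_0}.\tag{7.1}$$
Among the other multi-indices we treat the wide and the narrow ones separately. Fix one of these two classes. Let $\mathcal A_j$ consist of its members with
$$e^{6t_j}\le|a_\alpha|^{p-2}<e^{12t_j},$$
and let $c_j$ be the $\ell_p$ norm of the coefficients indexed by $\mathcal A_j$.

Fix $j$ and put $t=t_j$. Let $\mathcal A\subset\mathcal A_j$ be any subset whose coefficients have $\ell_p$ norm $c\in[e^{-t/2},e^{t/2}]$. Choose $\alpha\in\mathcal A$ with probability $|a_\alpha|^p/c^p$, and start from the state of size $m$ in which all variables are free. In this state
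$$\Lambda=\log|a_\alpha|^{p-2}-p\log c\in[5t,13t],\qquad\mathbb E\Lambda=\frac{H(\alpha)}m-2\log c.$$
Since $W\le1+1/t$, its cost satisfies $y^{(0)}\le\mathbb E\Lambda-2t+11$. By (4.3) and (2.2), its entropy satisfies $x^{(0)}\ge H(\alpha)/m-1$. Also $x^{(0)}\le H(\alpha)/m+t$. Hence
$$x^{(0)}-y^{(0)}-2t\ge2\log c-12,\qquad x^{(0)}+y^{(0)}\le Ct.\tag{7.2}$$

Apply Proposition 8 repeatedly to obtain states of size $\eta^im$, with entropies $x^{(i)}$ and costs $y^{(i)}$, for $0\le i\le N$. Put $\epsilon=C_1/t$. If $C_0$ is large, then $N\epsilon\le1/3$, and the numbers $\lambda_i=2(1-\epsilon)^{i-N}-1$ lie in $[1,2]$. They satisfy $\lambda_{i+1}+\epsilon=(1-\epsilon)\lambda_i$, so
$$x^{(i+1)}-\lambda_{i+1}y^{(i+1)}\ge(1-\epsilon)\big(x^{(i)}-\lambda_iy^{(i)}\big).$$
Iterating and using (7.2),
$$x^{(N)}-y^{(N)}\ge(1-\epsilon)^N\big(x^{(0)}+y^{(0)}\big)-2y^{(0)}\ge x^{(0)}-y^{(0)}-CN.$$

Apply Proposition 9 to the last state, of size $k=\eta^Nm\le N$, and also to the first state. With (7.2), this gives
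$$c\le e^{CN}\big(\Theta_k(t)+e^{-t/2}\big),\qquad c\le e^{Cm}\big(\Theta_m(t)+e^{-t/2}\big),\tag{7.3}$$
where $C$ does not depend on $C_0$.

If $c_j>e^{t/2}$, we could choose $\mathcal A$ with $e^{t/2}-1\le c\le e^{t/2}$, because $|a_\alpha|\le1$. As $\Theta_k\le1$ and $t\ge C_0N$, this contradicts the first inequality in (7.3) when $C_0$ is large. So $c_j\le e^{t/2}$. It follows that (7.3) holds with $c=c_j$, since it is trivial when $c_j<e^{-t/2}$.

By (6.2),
$$\|(c_j)\|_2\le e^{CN},\qquad\|(c_j)\|_1\le e^{Cm}.$$
Since $\frac1p=\frac12\big(1-\frac1m\big)+\frac1m$, Hölder's inequality gives
$$\|(c_j)\|_p\le\|(c_j)\|_2^{1-1/m}\,\|(c_j)\|_1^{1/m}\le e^{CN}.$$
Adding the two classes and (7.1), we conclude that
$$\|a\|_{p_m}\le e^{CN}\le\exp\Big(\frac{C\log m}{\log\log m}\Big).$$
Case (P) bounds $D_m$, and case (M) bounds $B_m^{\mathbb R}$. The finitely many small values of $m$ are covered by the classical inequality. ∎
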